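\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\cp}{\mathbb{C}P^2}
\newcommand{\cpbar}{\overline{\mathbb{C}P^2}}
\newcommand{\conn}{\mathbin{\#}}
\newcommand{\HFm}{\mathit{HF}^-}
\newcommand{\HFr}{\mathit{HF}_{\mathrm{red}}}
\newcommand{\HFh}{\widehat{\mathit{HF}}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
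\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\im}{im}
\numberwithin{equation}{section}

\title{Free groups of exotic diffeomorphisms of closed 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension other than four, the exotic diffeomorphisms of a closed manifold form a finite abelian group up to isotopy. We construct a closed symplectic 4-manifold for which this group contains a free group of rank two. We also construct examples with fundamental group $\Z$ for which it has a non-solvable finite quotient. The obstructions come from stacking copies of a self-cobordism, following Levine, Lidman, and Piccirillo, and use no families gauge theory.
\end{abstract}

\maketitle

\section{Introduction}

For a closed smooth manifold $X$, the non-trivial elements of the group
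\[
\E(X)=\ker\bigl(\pi_0\Diff(X)\to\pi_0\Homeo(X)\bigr)
\]
are called \emph{exotic diffeomorphisms}. This group is trivial in dimensions at most three. In dimensions at least five, smoothing theory \cite{KS} makes it a quotient of the finite abelian group $[S^1\wedge X_+,\mathit{Top}/O]$. In 1998, Ruberman \cite{Rub98} found the first exotic diffeomorphisms of 4-manifolds, and he went on to show that $\E(X)$ need not be finitely generated \cite{Rub99}. Many examples have followed. They include diffeomorphisms of connected sums \cite{BK20,Bar26}, the Dehn twist on $K3\conn K3$ \cite{KM20,Lin}, and diffeomorphisms of irreducible \cite{BK24} and, most recently, aspherical \cite{KLMM} closed 4-manifolds; see \cite{Kon} for a survey.

Thus finiteness fails badly in dimension four. Commutativity is harder to test. The usual obstructions count solutions to gauge-theoretic equations in one-parameter families. On $\E(X)$ such counts add under composition, so they vanish on every commutator. Non-abelian groups of exotic diffeomorphisms are known for open manifolds, by Gompf's work on exotic $\R^4$'s \cite{Gom18}, but to our knowledge the following has remained open.

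\begin{question}\label{q}
Is $\E(X)$ abelian for every closed smooth 4-manifold $X$?
\end{question}

We show that the answer is no, and that $\E(X)$ need not satisfy any group law at all. Our approach comes from Levine, Lidman, and Piccirillo \cite{LLP}. They distinguish smooth structures by cutting a 4-manifold along a non-separating hypersurface and stacking copies of the resulting self-cobordism. Any competing hypersurface fits inside a tall enough stack. We observe that the track of an isotopy also fits inside a tall enough stack, and this turns their method into an obstruction to isotopy.

\subsection{Constructions of exotic diffeomorphisms}

All of our diffeomorphisms arise by braiding parallel copies of a knot surgery.

\begin{construction}\label{constr:intro}
Suppose a 4-manifold contains $S\times T^2$, where $S$ is a compact surface. Perform Fintushel--Stern knot surgery on the tori $\{x_1\}\times T^2,\dots,\{x_n\}\times T^2$, using the same knot each time, and call the result $X$. A braid of the points $x_i$ in $S$ induces a diffeomorphism of $X$ which carries the surgered regions to one another.
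\end{construction}

We arrange that one circle factor of $T^2$ bounds a suitably framed topological disk outside the region being braided. This makes every half-twist topologically isotopic to the identity. We also arrange that the other circle factor is essential in $H_1(X)$, so that the surgered regions cross a non-separating hypersurface. This lets us recover the way they were permuted.

\begin{theorem}\label{thm:free}
There is a closed symplectic 4-manifold $X$ such that $\E(X)$ contains a free group of rank two.
\end{theorem}

In particular, every countable group is a quotient of a subgroup of $\E(X)$. The manifold in Theorem \ref{thm:free} has a large fundamental group. Question \ref{q} also has a negative answer for fundamental group $\Z$, and there we can produce non-abelian quotients of the whole of $\E(X)$.

\begin{theorem}\label{thm:Z}
For every $n\geq 2$, there is a smooth manifold $X_n$ homeomorphic to $S^1\times S^3\conn 4\cp\conn 18\cpbar$, and a finite quotient of $\E(X_n)$, such that some subgroup of this quotient surjects onto the symmetric group $\mathfrak S_n$. For $n\geq 5$, the quotient is not solvable.
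\end{theorem}

\begin{remark}
Our method requires $b_1>0$. It does not answer Question \ref{q} for simply connected manifolds.
\end{remark}

\subsection{Invariants of diffeomorphisms}

Let $W$ be the self-cobordism obtained by cutting $X$ along a non-separating hypersurface $Y$, and let $f$ be a diffeomorphism of $X$ preserving $Y$ and its two sides. We use the stacks $W\cup\dots\cup W$ in two ways.

First, we can close up a stack using $f|_Y$ in place of the identity. If $f$ is isotopic to the identity, a tall stack closed up in this way is diffeomorphic to an ordinary cyclic cover of $X$ (Lemma \ref{lem:stack}). For the diffeomorphisms of Construction \ref{constr:intro}, the Seiberg--Witten invariant of the closed-up stack counts the cycles of the underlying permutation. Applying this in finite covers of $X$ proves Theorem \ref{thm:free}. Regluing a self-cobordism by a symmetry of its boundary appears in \cite[Section 5.3]{LLP}, and tori built from closed braids appear in \cite{FS99}.

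Second, we can keep the part of $\HFr(Y)$ that survives through every stack. Its dimension is the lower bound that underlies the $\alpha$ invariant of \cite{LLP}, and the space itself is an instance of Gadgil's direct limit \cite{Gad}; see also \cite{EHL}. We show that $\E(X)$ acts on this space, up to deck transformations (Proposition \ref{prop:rep}). This proves Theorem \ref{thm:Z}.

\subsection{Additional results}

Krushkal, Mukherjee, Powell, and Warren \cite{KMPW} proved that if a diffeomorphism of a simply connected 4-manifold becomes isotopic to the identity after one stabilization, then it is isotopic to one supported in a contractible submanifold. Our examples show that this fails for fundamental group $\Z$.

\begin{theorem}\label{thm:local}
Each $X_n$ has an exotic diffeomorphism that becomes smoothly isotopic to the identity in $X_n\conn S^2\times S^2$, but is not smoothly isotopic to any composite of diffeomorphisms supported in compact simply connected submanifolds.
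\end{theorem}

\subsection*{Organization}
Section \ref{sec:background} collects the facts we need from gauge theory. Section \ref{sec:blocks} defines the diffeomorphisms and proves that they are topologically trivial. Section \ref{sec:invariants} develops the two obstructions. We prove Theorem \ref{thm:free} in Section \ref{sec:free}, and Theorems \ref{thm:Z} and \ref{thm:local} in Section \ref{sec:Z}.

\section{Gauge theory background}\label{sec:background}

We write $E_K$ for the exterior of an oriented knot $K\subset S^3$, with boundary parametrized by the meridian $\mu_K$ and the Seifert longitude $\lambda_K$. For the unknot $O$ we have $E_O=D^2\times S^1$, where $\mu_O$ is the $S^1$ factor and $\lambda_O=\partial D^2$.

\subsection{Seiberg--Witten invariants}

Let $X$ be a closed, connected, oriented 4-manifold with $b^+>1$, and put $H=H^2(X;\Z)/\text{torsion}$. Define
\[
\SW_X=\sum_{\mathfrak s}SW_X(\mathfrak s)\,e^{c_1(\mathfrak s)}\in\Z[H],
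\]
summing over spin$^c$ structures whose moduli space has expected dimension zero. We use two properties of this polynomial.

\begin{enumerate}
\item[(S1)] If $X$ is symplectic, then $\SW_X\neq0$. Indeed, the canonical spin$^c$ structure has invariant $\pm1$, and no other basic class differs from it by torsion \cite{Tau94,Tau95}.
\item[(S2)] Let $T\subset X$ be a torus with trivial normal bundle and $[T]\neq0$ in $H_2(X;\R)$. Let $X'$ be the result of knot surgery with a knot $J$: replace a neighborhood of $T$ by $E_J\times S^1$, gluing $\lambda_J$ to the meridian of $T$. Under the natural identification of cohomology groups,
\[
\SW_{X'}=\pm\,\SW_X\cdot\Delta_J\bigl(e^{2\mathrm{PD}[T]}\bigr).
\]
This formula is due to Fintushel and Stern \cite{FS98}. In this generality it follows from the product formula of \cite[Theorem 1.1]{Tau01} and the computation for $E_J\times S^1$ in \cite{MT}.
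\end{enumerate}

The \emph{Mahler measure} of a non-zero $P\in\Z[H]$ is
\[
M(P)=\exp\int_{\mathrm{Hom}(H,S^1)}\log|P|,
\]
where the integral is taken against Haar probability measure. It is finite, positive, multiplicative, and unchanged by automorphisms of $H$. So when $\SW_X\neq0$, the number $M(X)=M(\SW_X)$ is an invariant of the oriented diffeomorphism type of $X$.

Evaluation at a non-zero $h\in H$ pushes Haar measure forward to Haar measure on $S^1$. Hence $M(\Delta_J(e^h))=M(\Delta_J)$. For the figure-eight knot, $\Delta_J=-x+3-x^{-1}$, and (S2) gives
\begin{equation}\label{eq:mahler}
M(X')=\kappa\, M(X),\qquad \kappa=\tfrac{3+\sqrt5}{2}>1.
\end{equation}

\subsection{Heegaard Floer homology}

We work over $\F=\Z/2$, and only need the groups of integer homology spheres. For such a manifold $Y$, let $\HFr(Y)$ be the $U$-torsion submodule of $\HFm(Y)$. It is finite-dimensional over $\F$. If it has $m$ cyclic summands, then $\dim\HFh(Y)=1+2m$.

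\begin{enumerate}
\item[(H1)] A connected cobordism $W\colon Y\to Y'$ induces a map $F_W\colon\HFr(Y)\to\HFr(Y')$, the sum of the maps for all spin$^c$ structures. These maps satisfy the composition law \cite{OS06}, and they are natural under orientation-preserving diffeomorphisms \cite{JTZ,Zem15}. They do not depend on basepoints or on paths between basepoints \cite[Corollary F]{Zem15}.
\item[(H2)] There is an exact K\"unneth sequence \cite{OS04}
\[
0\to\HFm(Y_1)\otimes_{\F[U]}\HFm(Y_2)\to\HFm(Y_1\conn Y_2)\to\mathrm{Tor}_1^{\F[U]}\bigl(\HFm(Y_1),\HFm(Y_2)\bigr)\to0.
\]
For cobordisms $W_1$ and $W_2$, let $W_1\conn_I W_2$ be their sum along arcs joining the two ends. On $\HFr(Y_1)\otimes_{\F[U]}\HFr(Y_2)$, the first map in the sequence intertwines $F_{W_1}\otimes F_{W_2}$ with $F_{W_1\conn_I W_2}$ \cite[Proposition 4.4]{OS03}; see also \cite{Zem21}.
\end{enumerate}

\section{Topological building blocks}\label{sec:blocks}

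\subsection{Braiding knot exteriors}

Let $S$ be a compact, connected, oriented surface with non-empty boundary. Fix disjoint parametrized disks $D_1,\dots,D_n$ in its interior, with centers $x_1,\dots,x_n$. We call these disks \emph{slots}.

\begin{definition}
For a list of knots $\JJ=(J_1,\dots,J_n)$, let $N(\JJ)$ be the 3-manifold obtained from $S\times S^1$ by replacing each $D_i\times S^1=E_O$ with $E_{J_i}$, matching meridians and longitudes.
\end{definition}

Thus $N(\JJ)\times S^1$ is the result of knot surgery on the tori $\{x_i\}\times T^2$ in $S\times T^2$. When $S$ is a disk, $N(\JJ)$ is the exterior of $J_1\conn\cdots\conn J_n$, with meridian $\{\pt\}\times S^1$.

\begin{definition}
Let $\Gamma(S)$ be the group of diffeomorphisms $b$ of $S$ such that:
\begin{itemize}
\item $b$ is the identity near $\partial S$ and is isotopic to the identity rel $\partial S$;
\item for some permutation $\pi_b\in\mathfrak S_n$, the map $b$ carries each $D_i$ to $D_{\pi_b(i)}$, respecting the parametrizations on a neighborhood of the slots.
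\end{itemize}
When all of the $J_i$ equal one knot $J$, define a diffeomorphism $\phi_b$ of $N(\JJ)$ as follows. Away from the slots it is $b\times\id$. It sends the $i$th copy of $E_J$ to the $\pi_b(i)$th copy by the identity.
\end{definition}

The map $b\mapsto\phi_b$ is a homomorphism. An embedded arc joining two slots, and otherwise missing all slots, determines a \emph{half-twist} in $\Gamma(S)$. It exchanges the two slots and is supported in a disk neighborhood of their union with the arc. In particular $\Gamma(S)\to\mathfrak S_n$ is onto. For $S$ a disk, this is the familiar braiding of the summands of a composite knot; compare \cite{Bud07}.

\subsection{Topological triviality}

We measure framings of $\mu_K\times\{\pt\}$ in the 3-torus $\partial E_K\times S^1$ against the translation-invariant framing. Let $P_K$ be obtained from $E_K\times S^1$ by attaching a $0$-framed 2-handle along this circle.

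The next lemma is a one-parameter version of the fact that knot surgery dissolves after stabilization \cite{Akb,Auc}. It rests on the observation that a family of knotted arcs can be untied in four dimensions \cite{Bud08}.

\begin{lemma}\label{lem:zero}
Let $\phi$ be a diffeomorphism of $E_K$ that is the identity near the boundary. Extend $\phi\times\id$ over the 2-handle by the identity. The resulting diffeomorphism of $P_K$ is smoothly isotopic to the identity rel boundary.
\end{lemma}

\begin{proof}
Write $E_K$ as the complement in $B^3=D^2\times[0,1]$ of a tubular neighborhood $\nu(k)$ of a knotted arc $k$. Write $S^1$ as a union of two intervals $I\cup I'$. Then $\nu(k)\times I$ is a $0$-framed 2-handle attached to $E_K\times S^1$ along a meridian. Hence $P_K$ is the complement in $B^3\times S^1$ of $Q=\nu(k)\times I'$. Note that $Q$ is a tubular neighborhood of the single arc $k\times\{0\}$, where $0$ denotes the midpoint of $I'$.

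Extend $\phi$ by the identity over $\nu(k)$. By Cerf's theorem \cite{Cerf}, there is an isotopy $\phi_s$ of $B^3$, supported in the interior, from the identity to this extension. The restrictions $(\phi_s\times\id)|_Q$ form a loop of embeddings of $Q$ in $B^3\times S^1$, fixed near the ends of $Q$. Suppose this loop is null-homotopic. Then the isotopy extension fibration shows that $\phi_1\times\id$ is isotopic to the identity rel $Q$ and the boundary, which is the assertion of the lemma.

Up to weak equivalence, embeddings of $Q$ are framed arcs. The framings of a given arc, fixed at its ends, form a copy of $\Omega SO(3)$, and $\pi_1\Omega SO(3)=\pi_2SO(3)=0$. So it suffices to contract the loop of unframed arcs $u\mapsto(c_s(u),0)$, where $c_s=\phi_s\circ k$.

We may assume that $k$ is vertical near its ends. Choose $\delta>0$ so that, for all $s$, we have $c_s(u)=(0,u)$ when $u\notin(\delta,1-\delta)$, and $c_s(u)\in D^2\times(\delta,1-\delta)$ otherwise. Choose a small smooth function $h\colon[0,1]\to I'$ that vanishes near the endpoints and has $h'>0$ on $[\delta,1-\delta]$. For $r\in[0,1]$, use the two homotopies
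\[
u\mapsto\bigl(c_s(u),\,r\,h(u)\bigr),\qquad\text{then}\qquad
u\mapsto\bigl((1-r)\,c_s(u)+r\,(0,u),\ h(u)\bigr).
\]
The arcs in the first homotopy are embedded because $c_s$ is. In the second, the middle portion is embedded because $h'>0$ there, and it stays disjoint from the end portions by convexity. The final arc does not depend on $s$, so the loop is null-homotopic.
\end{proof}

To obtain topological triviality, the $0$-framed handle only needs to exist topologically.

\begin{proposition}\label{prop:top}
Let $X$ be a closed oriented smooth 4-manifold containing $E_K\times S^1$ with connected complement. Suppose that $X$ also contains:
\begin{enumerate}
\item[(a)] a $(-1)$-framed 2-handle $h$ attached to $E_K\times S^1$ along $\mu_K\times\{\pt\}$;
\item[(b)] a compact simply connected 4-manifold $C$, disjoint from $(E_K\times S^1)\cup h$, whose boundary is a homology sphere and whose intersection form is odd and indefinite.
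\end{enumerate}
Let $\phi$ be as in Lemma \ref{lem:zero}, and extend $\phi\times\id$ by the identity to a diffeomorphism $f$ of $X$. Then $f$ is topologically isotopic to the identity. Moreover, $f\conn\id$ is smoothly isotopic to the identity in $X\conn S^2\times S^2$, where the sum is taken in $C$.
\end{proposition}

\begin{proof}
Put $R=(E_K\times S^1)\cup h$. Tubing the core of $h$ to a sphere of square $+1$ produces a $0$-framed disk. So $R\conn\cp$, with the sum taken in $h$, contains a copy of $P_K$ extending $E_K\times S^1$.

The form of $C$ is $\langle1\rangle\oplus q$ for some odd form $q$. Simply connected topological 4-manifolds with a given homology sphere boundary and a given odd form are classified by the Kirby--Siebenmann invariant, and both values occur \cite{FQ,Boy}. Hence $C$ is homeomorphic to $C'\conn\cp$ for some topological manifold $C'$. It follows that $X=X'\conn\cp$ topologically, where $X'$ contains $R$ and the sum is taken along a ball in $C'$.

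The complement of $E_K\times S^1$ in $X'$ is connected. By the annulus theorem \cite{FQ}, some homeomorphism of $X'$ that fixes $E_K\times S^1$ pointwise carries this ball to a smooth ball in $h$. Therefore $R\conn\cp$ embeds topologically in $X$, extending the inclusion of $E_K\times S^1$, and so does $P_K$. Extending the isotopy of Lemma \ref{lem:zero} by the identity gives a topological isotopy from $f$ to the identity.

Since $C$ is simply connected and not spin, $C\conn S^2\times S^2\cong C\conn\cp\conn\cpbar$ \cite[Section 5.2]{GS}. So this manifold contains a smooth sphere of square $+1$. Tubing the core of $h$ to it embeds $P_K$ smoothly in $X\conn S^2\times S^2$, and Lemma \ref{lem:zero} applies again.
\end{proof}

\section{Invariants of diffeomorphisms from hypersurfaces}\label{sec:invariants}

In this section, $X$ is a closed, connected, oriented 4-manifold, and $\widetilde X\to X$ is a connected infinite cyclic cover with generating deck transformation $\tau$. Both constructions below adapt the compactness argument in \cite[Proposition 4.3]{LLP}.

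\subsection{Twisted cyclic covers}

\begin{lemma}\label{lem:stack}
Let $g_s$, for $s\in[0,1]$, be a smooth isotopy of $\widetilde X$ that commutes with $\tau$ and starts at the identity. For all large $m$, the quotient $\widetilde X/\langle\tau^mg_1\rangle$ is a closed manifold, orientation-preservingly diffeomorphic to $\widetilde X/\langle\tau^m\rangle$.
\end{lemma}

\begin{proof}
Choose a proper function $\ell\colon\widetilde X\to\R$ with $\ell\circ\tau=\ell+1$. Since $X$ is compact and $g_s$ commutes with $\tau$, there is a constant $c$ with $|\ell\circ g_s-\ell|\leq c$ for all $s$. Take $m\geq c+1$. The diffeomorphism
\[
(x,s)\mapsto(\tau^mg_s(x),s)
\]
of $\widetilde X\times[0,1]$ increases $\ell$ by an amount between $1$ and $m+c$. It therefore generates a free, properly discontinuous, cocompact action. The quotient is a compact oriented manifold with a submersion to $[0,1]$. By Ehresmann's theorem, the fibers over $0$ and $1$ are diffeomorphic.
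\end{proof}

\subsection{An action on Floer homology}

Now suppose that $\pi_1(X)=\Z$, and that $X$ is obtained by gluing the ends of a self-cobordism $W$ of a homology sphere $Y$. Then $\widetilde X$ is a two-sided infinite stack of copies of $W$.

A \emph{cut} is a smoothly embedded homology sphere in $\widetilde X$ that separates the two ends, oriented as the boundary of the lower side. Write $Y_1<Y_2$ if $Y_2$ lies entirely on the upper side of $Y_1$. In that case the two cuts bound a compact connected cobordism $[Y_1,Y_2]$. The cuts form a directed set in which the lifts of $Y$ are cofinal.

\begin{definition}
Let $\HH(X)=\varinjlim\HFr(Y')$, where the limit runs over all cuts $Y'$ and uses the maps $F_{[Y_1,Y_2]}$.
\end{definition}

Restricting to the lifts of $Y$ and applying Fitting's lemma identifies $\HH(X)$ with the eventual image
\begin{equation}\label{eq:eventual}
\bigcap_{m\geq1}\im F_W^m\subset\HFr(Y).
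\end{equation}
In particular, $\HH(X)$ is finite.

By (H1), any diffeomorphism $g$ of $\widetilde X$ that preserves the orientation and each end induces an automorphism $g_*$ of $\HH(X)$. Under \eqref{eq:eventual}, the deck transformations act as the powers of $F_W$. Let $G(X)$ be the centralizer of $\tau_*$ in $GL(\HH(X))$, modulo $\langle\tau_*\rangle$. This is a finite group. Let $\mathcal M(X)$ be the group of smooth mapping classes that preserve the orientation and act trivially on $H_1(X)$. It contains $\E(X)$.

\begin{proposition}\label{prop:rep}
Lifting diffeomorphisms to $\widetilde X$ defines a homomorphism $\rho\colon\mathcal M(X)\to G(X)$ with the following properties.
\begin{enumerate}
\item If $f$ preserves $Y$ and its two sides, then $\rho(f)$ is represented by the restriction of $(f|_Y)_*$ to \eqref{eq:eventual}.
\item If $f$ is supported in a compact simply connected submanifold, then $\rho(f)=1$.
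\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that, on each cut, $g$ agrees with some compactly supported diffeomorphism of $\widetilde X$. We claim that $g_*=\id$. Given a cut $Y_1$, let $g'$ be such a diffeomorphism for $Y_1$. Choose a cut $Y_2$ above $Y_1$ and above the support of $g'$. Then $g'$ carries $[Y_1,Y_2]$ to $[g(Y_1),Y_2]$ and fixes $Y_2$ pointwise. By (H1),
\[
F_{[g(Y_1),Y_2]}\circ(g|_{Y_1})_*=F_{[Y_1,Y_2]}.
\]
So every element of $\HFr(Y_1)$ has the same image in the limit as its image under $g$, which proves the claim.

A diffeomorphism representing an element of $\mathcal M(X)$ has a lift that commutes with $\tau$, unique up to powers of $\tau$. If the diffeomorphism is isotopic to the identity, then so is one of its lifts. By the isotopy extension theorem, that lift agrees on each cut with a compactly supported diffeomorphism, so it acts trivially. Hence $\rho$ is a well-defined homomorphism.

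For (1), use the lift that preserves a chosen lift of $Y$. For (2), the submanifold lifts to a locally finite family of disjoint compact copies, and $f$ has a lift supported in their union. A cut meets only finitely many of these copies, so the claim applies.
\end{proof}

\section{Free subgroups via twisted cyclic covers}\label{sec:free}

\subsection{The manifold}

We write $T^2=S^1_u\times S^1_v$, with $S^1_v=\R/\Z$. Recall from \cite{GS} that the $K3$ surface $E(2)$ is the union of a nucleus and a simply connected Milnor fiber, meeting along a homology sphere. The nucleus contains a regular fiber $F$ together with a $(-1)$-framed disk bounded by a vanishing cycle. The Milnor fiber has intersection form $2(-E_8)\oplus2\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

\begin{construction}\label{constr:free}
Let $S$ be a pair of pants with two slots. Form a closed genus three surface $\Sigma\supset S$ by doubling $S$ and taking the connected sum of the second copy with a torus. Let $a$ be a non-separating curve in this torus summand. There is a retraction $r\colon\Sigma\to S$ that is constant near $a$.

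The torus $L=a\times S^1_u\times\{0\}$ in $\Sigma\times T^2$ is Lagrangian and homologically essential. Form the fiber sum of $\Sigma\times T^2$ and $E(2)$ along $L$ and $F$, using the product framings and identifying $S^1_u$ with the vanishing cycle. Blow up one point of the Milnor fiber, and call the result $Z$.

Let $J$ be the figure-eight knot. Define $X$ by replacing $(S\times S^1_u)\times S^1_v\subset Z$ with $N(J,J)\times S^1_v$. For $b\in\Gamma(S)$, let $f_b$ be the diffeomorphism $\phi_b\times\id$, extended by the identity to $X$.
\end{construction}

The manifold $Z$ is symplectic by \cite[Corollary 1.7]{Gom95}, and it has $b^+>1$. Since $J$ is fibered and the tori $\{x_i\}\times T^2$ are symplectic, $X$ is also symplectic \cite{FS98}.

\begin{lemma}\label{lem:half}
If $b\in\Gamma(S)$ is a half-twist, then $[f_b]\in\E(X)$.
\end{lemma}

\begin{proof}
The half-twist is supported in a disk $D\subset S$ containing both slots. The part of $X$ over $D$ is $E_{J\conn J}\times S^1_v$, with meridian $S^1_u$, and its complement is connected.

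Choose an embedded arc $\beta$ in $\Sigma$, outside $D$, running from $\partial D$ to $a$ and meeting $a$ only at its endpoint. The annulus $\beta\times S^1_u\times\{0\}$ joins the meridian to a copy of the vanishing cycle on the boundary of a neighborhood of $L$. It carries the translation-invariant framing at one end to the translation-invariant framing at the other. Its union with the vanishing disk is the core of a handle as in Proposition \ref{prop:top}(a). The blown-up Milnor fiber satisfies condition (b).
\end{proof}

\subsection{Counting cycles}

Let $\widehat S\to S$ be a finite connected regular cover with deck group $Q$. The two slots lift to $2|Q|$ slots. For $b\in\Gamma(S)$, lifting an isotopy from the identity to $b$ gives an element $\hat b\in\Gamma(\widehat S)$. It is the unique lift of $b$ that is the identity near the boundary.

\begin{proposition}\label{prop:cycles}
If $f_b$ is smoothly isotopic to the identity, then $\hat b$ preserves every slot of $\widehat S$.
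\end{proposition}

\begin{proof}
We first describe a cover of $X$. The map $r\times\mathrm{pr}_v\colon\Sigma\times T^2\to S\times S^1_v$ sends a neighborhood of $L$ into a point times a short interval. It therefore induces a map $Z\to S\times S^1_v$. Precompose with the map $X\to Z$ that collapses each copy of $E_J$ onto $E_O$. Pulling back $\widehat S\times\R$ gives connected covers $\widetilde Z\to Z$ and $\widetilde X\to X$, each with deck group $Q\times\Z$. Let $\tau$ generate the $\Z$ factor.

The preimage of $N(J,J)\times S^1_v$ in $\widetilde X$ is $\widehat N\times\R$, where $\widehat N$ is built from $\widehat S\times S^1_u$ by putting $E_J$ in every slot. Extending $\phi_{\hat b}\times\id$ by the identity gives a lift $\tilde f$ of $f_b$.

Now lift an isotopy from the identity to $f_b$ to an isotopy $g_s$ of $\widetilde X$ with $g_0=\id$. It commutes with the deck group, and $g_1=q\circ\tilde f$ for some deck transformation $q$. The exceptional sphere of the blow-up lifts to disjoint spheres of square $-1$, which the deck group permutes freely. These spheres represent distinct homology classes. Both $g_1$ and $\tilde f$ fix each of these classes, so $q=1$. By Lemma \ref{lem:stack}, applied to the cover $\widetilde X\to\widetilde X/\langle\tau\rangle$, we have
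\begin{equation}\label{eq:diffeo}
\widetilde X/\langle\tau^m\tilde f\rangle\cong\widetilde X/\langle\tau^m\rangle
\end{equation}
for large $m$. We compute the Mahler measure of each side.

Let $Z_m=\widetilde Z/\langle\tau^m\rangle$. As a finite cover of $Z$, it is symplectic with $b^+>1$. By (S1), $M(Z_m)$ is defined and positive. Let $Z_m'$ be obtained from $Z_m$ by replacing $\widehat S\times S^1_u\times\R/m\Z$ with the mapping torus of $\hat b\times\id_{S^1_u}$. Since $\hat b$ is isotopic to the identity rel boundary, $Z_m'\cong Z_m$.

Each cycle $c$ of the permutation $\pi_{\hat b}$ sweeps out a closed curve in the mapping torus of $\hat b$. Its product with $S^1_u$ is a torus $T_c\subset Z_m'$. The first return map on each slot is the identity, so the slots in $c$ sweep out a product neighborhood of $T_c$. For the same reason, the corresponding copies of $E_J$ sweep out $E_J\times S^1$ in the left side of \eqref{eq:diffeo}. So that manifold is obtained from $Z_m'$ by one knot surgery along each of the disjoint tori $T_c$.

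Let $\widehat\Sigma\supset\widehat S$ be the cover of $\Sigma$ pulled back by $r$. The closed surface $\widehat\Sigma\times\{\pt\}\times\{1/2\}$ lies in $Z_m'$, because it misses the lifts of $L$. It meets $T_c$ transversely in $|c|$ points, all of the same sign. Hence each $T_c$ is non-zero in real homology, and it remains so after the other knot surgeries. If $\pi_{\hat b}$ has $k$ cycles, then \eqref{eq:mahler} gives
\[
M\bigl(\widetilde X/\langle\tau^m\tilde f\rangle\bigr)=\kappa^{k}M(Z_m).
\]
The same computation for the identity gives $M(\widetilde X/\langle\tau^m\rangle)=\kappa^{2|Q|}M(Z_m)$. Since $\kappa>1$, equation \eqref{eq:diffeo} forces $k=2|Q|$. That is, $\pi_{\hat b}$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Choose arcs $\delta_0,\delta_1,\delta_2$ from $x_1$ to $x_2$ that form a theta graph onto which $S$ deformation retracts. The loops $\gamma_i=\delta_0\delta_i^{-1}$, for $i=1,2$, are a free basis of $\pi_1(S,x_1)$. Let $\sigma_i$ be a half-twist along $\delta_i$, and put $b_i=\sigma_i\circ\sigma_0^{-1}$ for $i=1,2$. By Lemma \ref{lem:half}, both $[f_{b_1}]$ and $[f_{b_2}]$ lie in $\E(X)$.

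Each $b_i$ fixes $x_1$. It is the end of an isotopy that drags $x_1$ along $\delta_0$ and back along $\delta_i$, up to homotopy, and so around $\gamma_i$. Let $b$ be a non-empty reduced word in $b_1$ and $b_2$. Concatenating these isotopies shows that $b$ drags $x_1$ around the corresponding word in $\gamma_1$ and $\gamma_2$, read in reverse order. This is a non-trivial element of $\pi_1(S,x_1)$.

Free groups are residually finite, so this element survives in some finite quotient $Q$. In the corresponding cover $\widehat S$, the map $\hat b$ moves a lift of $x_1$ to a different lift. By Proposition \ref{prop:cycles}, $f_b$ is not smoothly isotopic to the identity. Hence $[f_{b_1}]$ and $[f_{b_2}]$ freely generate a subgroup of $\E(X)$.
\end{proof}

\section{Non-solvable quotients with $\pi_1=\Z$}\label{sec:Z}

\subsection{The manifolds}

We use the following results of Levine, Lidman, and Piccirillo. See Construction 5.1, Remark 5.2, Proposition 5.3, the proof of Theorem 5.4, Lemma 3.16, and Theorem 9.1 of \cite{LLP}.

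\begin{theorem}[\cite{LLP}]\label{thm:LLP}
There are a 3-manifold $Y^\circ$ with torus boundary, and a self-cobordism $\W^\circ$ of $Y^\circ$ that is a product along this torus, with the following properties for every knot $K$.
\begin{enumerate}
\item $Y^K=Y^\circ\cup E_K$ is a homology sphere. Its self-cobordism $\W^K=\W^\circ\cup(E_K\times[0,1])$ is simply connected, with intersection form $2\langle1\rangle\oplus9\langle-1\rangle$.
\item $\W^\circ$ contains a $(-1)$-framed 2-handle attached to $E_K\times[0,1]$ along $\mu_K\times\{\pt\}$.
\item $F_{\W^K}$ is an automorphism of $\HFr(Y^K)$.
\item $\dim\HFh(Y^K)=1+4\dim\HFK(K)$, and $\HFm(Y^O)\cong\F[U]\oplus\F^2$.
\end{enumerate}
\end{theorem}

The next step is the circle sum of \cite[Section 5.2]{LLP}. Here its purpose is to supply a topological $\cp$ summand without destroying the Floer homology.

\begin{construction}
Let $V_K=\W^K\conn_I\W^O$. The sum is taken along framed vertical arcs in $\W^\circ$ that match up at the two ends and miss the handle in Theorem \ref{thm:LLP}(2). Then $V_K$ is a self-cobordism of $M_K=Y^K\conn Y^O$. Let $X_K$ be obtained by gluing its ends. We have decompositions
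\[
M_K=M^\circ\cup E_K,\qquad V_K=V^\circ\cup(E_K\times[0,1]),
\]
in which $M^\circ$ and $V^\circ$ do not depend on $K$.
\end{construction}

The cobordism $V_K$ is simply connected, with intersection form $4\langle1\rangle\oplus18\langle-1\rangle$. By \cite[Proposition 4.4]{LLP}, $X_K$ is homeomorphic to $S^1\times S^3\conn4\cp\conn18\cpbar$.

The manifold $X_K$ contains $E_K\times S^1$ with connected complement, and the hypotheses of Proposition \ref{prop:top} hold. Condition (a) is Theorem \ref{thm:LLP}(2). For (b), take $C$ to be the summand $\W^O$ with a neighborhood of its arc removed, pushed slightly into its own interior. Its boundary is $-Y^O\conn Y^O$.

Write $\HH_K\subset\HFr(M_K)$ for the eventual image of $F_{V_K}$, so that $\HH_K\cong\HH(X_K)$. Write $t$ for the automorphism of $\HH_K$ given by $F_{V_K}$.

\begin{lemma}\label{lem:dim}
We have $\dim\HH_O\leq12$, and $\dim\HH_K\geq4\dim\HFK(K)$ for every knot $K$.
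\end{lemma}

\begin{proof}
By (H2) and Theorem \ref{thm:LLP}(4), $\dim\HFr(M_O)=2+2+4+4=12$. This gives the first bound.

By Theorem \ref{thm:LLP}(4), $\HFr(Y^K)$ has $2\dim\HFK(K)$ cyclic summands, and $\HFr(Y^O)\cong\F^2$. Their tensor product over $\F[U]$ therefore has dimension $4\dim\HFK(K)$. It is a direct summand of $\HFm(Y^K)\otimes_{\F[U]}\HFm(Y^O)$, so it injects into $\HFr(M_K)$. By (H2) and Theorem \ref{thm:LLP}(3), $F_{V_K}$ restricts to an automorphism of its image. That image is thus contained in $\HH_K$.
\end{proof}

\subsection{Permuted subspaces}

A \emph{cobordism of exteriors} $A\colon E_K\to E_{K'}$ is a compact connected oriented 4-manifold with boundary $-E_K\cup(T^2\times[0,1])\cup E_{K'}$. Gluing it to $M^\circ\times[0,1]$ gives a cobordism $\widehat A\colon M_K\to M_{K'}$.

After absorbing collars, both $V_K\cup\widehat A$ and $\widehat A\cup V_{K'}$ are diffeomorphic rel boundary to $V^\circ\cup A$. Hence $F_{\widehat A}$ restricts to a map
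\[
A_*\colon\HH_K\to\HH_{K'}
\]
that commutes with $t$. These maps respect composition. In the same way, a diffeomorphism of exteriors that respects the boundary parametrizations induces an isomorphism commuting with $t$.

From now on, $J$ is the square knot, for which $\dim\HFK(J)=9$. By Zeeman's theorem \cite{Zee}, $J$ is an equatorial cross-section of an unknotted 2-sphere in $S^4$. The exterior of this sphere is $S^1\times B^3\cong E_O\times[0,1]$, and $E_J$ divides it into two pieces. So there are cobordisms of exteriors
\[
A\colon E_O\to E_J,\qquad B\colon E_J\to E_O,\qquad\text{with}\qquad A\cup B\cong E_O\times[0,1].
\]
We use them to split summands off Floer homology, as is done with ribbon cobordisms in \cite{DLVW}.

Let $S$ be a disk with $n$ slots, and let $K$ be the connected sum of $n$ copies of $J$, so that $E_K=N(J,\dots,J)$. Let $E_i$ be the manifold $N(O,\dots,J,\dots,O)$, with $J$ in the $i$th slot only. It is a copy of $E_J$, and we write $\HH_i$ for the corresponding copy of $\HH_J$.

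Define $A_i\colon E_i\to E_K$ by inserting a copy of $A$ in every slot except the $i$th, and taking the product cobordism elsewhere. Define $B_i\colon E_K\to E_i$ in the same way using $B$. Put
\[
I_i=(A_i)_*(\HH_i)\subset\HH_K.
\]

\begin{lemma}\label{lem:perm}
The subspaces $I_1,\dots,I_n$ are distinct and $t$-invariant. For $b\in\Gamma(S)$, we have $(\phi_b)_*(I_i)=I_{\pi_b(i)}$.
\end{lemma}

\begin{proof}
Invariance holds because $(A_i)_*$ commutes with $t$.

The composite $A_j\cup B_j$ is a product, so $(B_j)_*(I_j)=\HH_j$. By Lemma \ref{lem:dim}, this space has dimension at least $36$.

Now let $i\neq j$. The composite $A_i\cup B_j$ has a copy of $B$ in slot $i$, a copy of $A$ in slot $j$, and products in the other slots. Slide the copy of $B$ below the copy of $A$. This exhibits $A_i\cup B_j$ as a composite of two cobordisms of exteriors that meet along $N(O,\dots,O)=E_O$. Hence $(B_j)_*(I_i)$ has dimension at most $\dim\HH_O\leq12$. It follows that $I_i\neq I_j$.

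Finally, $b$ induces a diffeomorphism $A_i\to A_{\pi_b(i)}$. It is $b\times\id\times\id$ away from the slots, and it identifies the pieces in corresponding slots by the identity. On the outgoing end it restricts to $\phi_b$. On the incoming end it restricts to a diffeomorphism $E_i\to E_{\pi_b(i)}$, which carries $\HH_i$ onto $\HH_{\pi_b(i)}$. The last assertion follows from (H1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
Take $X_n=X_K$, with $K$ as above. For $b\in\Gamma(S)$, extend $\phi_b\times\id$ by the identity to a diffeomorphism $f_b$ of $X_n$. By Proposition \ref{prop:top}, $b\mapsto[f_b]$ is a homomorphism $\Gamma(S)\to\E(X_n)$.

By Proposition \ref{prop:rep}(1), $\rho(f_b)$ is represented by $(\phi_b)_*$. Suppose $\rho(f_b)=1$. Then $(\phi_b)_*$ is a power of $t$, so it preserves each $I_i$. By Lemma \ref{lem:perm}, $\pi_b$ is trivial.

Therefore $\rho(f_b)\mapsto\pi_b$ is a well-defined surjection from a subgroup of the finite group $\rho(\E(X_n))$ onto $\mathfrak S_n$.
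\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose $b\in\Gamma(S)$ with $\pi_b\neq1$. We have just seen that $\rho(f_b)\neq1$. By Proposition \ref{prop:rep}(2), $f_b$ is not isotopic to a composite of diffeomorphisms supported in compact simply connected submanifolds. By Proposition \ref{prop:top}, it is topologically isotopic to the identity, and it becomes smoothly isotopic to the identity after one stabilization.
\end{proof}

\end{document}
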